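\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=.95in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\red}{red}
\newcommand{\U}{\mathcal U}
\newcommand{\Ga}{\mathbf G_a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[subsection]{Definition}
\newtheorem{Remark}[subsection]{Remark}

\title{Uniformization of threefolds over valued fields of prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a function field of transcendence degree at most three over a complete algebraically closed nonarchimedean field $k$ of characteristic $p>0$, and equip $K$ with any rank one valuation extending that of $k$. We prove that the completion of $K$ is unramified over the completion of a subfield generated by three elements, and that the valuation ring of $K$ is a filtered colimit of strictly semistable algebras over the valuation ring of $k$. When $K$ has separable completion, ramification can be eliminated in $K$ itself. No extension of $K$ is taken and there is no restriction on $p$. These results extend the uniformization theorems of Kuhlmann and Temkin from curves to threefolds.
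\end{abstract}

\section{Introduction}

The valuation-theoretic approach to local uniformization writes a valued function field $K$ as a finite extension of a rational function field, uniformizes the latter, and tries to ascend to $K$. Datta \cite{Dat21}, proving a conjecture of Knaf, determined when the valuation ring upstairs is essentially of finite type over the one downstairs. One of the two conditions is that the extension have no defect. In residue characteristic $p$ defect does occur, and the real question is whether a better choice of the rational subfield removes it. Over a valued ground field the expected answer is as follows; see \cite{Kuh10, Kuh19, Tem17, Tem23}. We write $K^\circ$ for the valuation ring of $K$ and $K^h$ for its Henselization.

\begin{Conjecture}\label{conj}
Let $K$ be a valued function field of transcendence degree $d$ over an algebraically closed valued field $k$.
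\begin{enumerate}
\item (Elimination of ramification.) There is a transcendence basis $t_1,\dots,t_d$ of $K/k$ such that $K^h$ is unramified over $k(t_1,\dots,t_d)^h$.
\item (Local uniformization.) $K^\circ$ is a filtered union of log smooth $k^\circ$-algebras.
\end{enumerate}
\end{Conjecture}

\noindent Part (2) is a local form of semistable reduction. In residue characteristic $p$, results in this direction are available
\begin{itemize}
\item for $d=1$, through the semistable reduction of curves and the theorems of Kuhlmann \cite{Kuh10, Kuh19} and Temkin \cite{Tem10} (see also \cite{DL26});
\item for Abhyankar valuations \cite{KK05, Kuh10};
\item for $d\leq 3$ when $k$ is \emph{trivially} valued, by Cossart and Piltant \cite{CP08, CP09}, who also resolve schemes of absolute dimension three \cite{CP19};
\item for all $d$ after replacing $K$ by a finite extension \cite{dJ96, KK09, Tem13, Tem17}, or by its perfection \cite{AD21}.
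\end{itemize}
We know of no published result covering all rank one valuations over a nontrivially valued $k$ when $d=2$ or $d=3$. For $d=3$ the models over $k^\circ$ have absolute dimension four, and the transcendence defect can be three.

Call a $k^\circ$-algebra \emph{strictly semistable of index $r$} if it is smooth over $k^\circ[x_0,\dots,x_r]/(x_0\cdots x_r-\pi)$ for some nonzero $\pi\in k^\circ$. Index $0$ means smooth. Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $k$ be a complete, algebraically closed, nontrivially valued field of rank one and characteristic $p>0$. Let $K/k$ be a function field of transcendence degree $d\leq 3$ with a rank one valuation extending that of $k$, and let $r$ be the rational rank of $|K^\times|/|k^\times|$.
\begin{enumerate}
\item[(i)] There are $t_1,\dots,t_d\in\widehat K$ such that $\widehat K$ is a finite unramified extension of the completion of $k(t_1,\dots,t_d)$.
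\item[(ii)] $K^\circ$ is a filtered colimit of strictly semistable $k^\circ$-algebras of index $r$. In particular, if $|K^\times|=|k^\times|$, it is a filtered colimit of smooth $k^\circ$-algebras.
\item[(iii)] If $\widehat K/K$ is separable, then Conjecture \ref{conj}(1) holds for $K$. If moreover $K/k$ is immediate, then $K^h=k(t_1,\dots,t_d)^h$ for suitable $t_i\in K$.
\end{enumerate}
\end{Theorem}

The theorem falls short of Conjecture \ref{conj} for $d\le 3$ in three respects. We treat only rank one and equal characteristic. In (ii) we obtain a colimit and not a union, so the semistable algebras need not be birational models of $K$. Finally, without the hypothesis of (iii), ramification is eliminated only after completion.

As in \cite{Tem13}, the proof reduces to adjoining one $p$-th root $f^{1/p}$ to a field that is topologically generated by one element $w$ over a subfield $E$. We attach a degree to $f$ and $w$, and lower it by changing both $E$ and $w$. There are two mechanisms. If the last generator of $E$ can only be approximated by algebraic elements of unbounded degree, a degree count yields a better variable. Otherwise the problem has a unipotent symmetry group. We show that this group is split, and an additive subgroup then provides the variable. We do not use resolution of singularities.

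The paper is organized as follows. Section \ref{sec:conv} fixes terminology and lists the results we quote. Section \ref{sec:tubes} describes extensions generated by one element, and Section \ref{sec:degree} introduces the degree. The two mechanisms are the subject of Sections \ref{sec:exchange} and \ref{sec:towers}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Conventions and basic terminology}\label{sec:conv}

The field $k$ is always as in Theorem \ref{thm:main}, and valuations are written as real absolute values. An \emph{analytic field} is a complete valued extension of $k$. For an analytic subfield $E\subset K$, the closure of $E(y_1,\dots,y_n)$ in $K$ is denoted $E\{y_1,\dots,y_n\}$. We write $E^a$ for an algebraic closure, and $E\la T/\rho\ra$ for the Tate algebra of radius $\rho$. The sum of the residual transcendence degree of $K/E$ and the rational rank of $|K^\times|/|E^\times|$ is denoted $\rk(K/E)$. It is additive in towers and at most the transcendence degree of any dense subfield containing $E$.

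\begin{Definition}
An analytic field $K$ has \emph{type $(a,m)$} if it is finite over some $k\{x_1,\dots,x_a,y_1,\dots,y_m\}$ with $\rk(K/k)=\rk(k\{x_1,\dots,x_a\}/k)=a$. Fields of type $(a,0)$ are called \emph{Abhyankar}. When the type $(a,m)$ is fixed and $m\geq1$, a \emph{presentation} of $K$ is an expression $K=E\{y\}$ with $E$ of type $(a,m-1)$. We call $K$ \emph{simple} if it has a presentation.
\end{Definition}

A field $K$ of type $(a,m)$ has $[K:K^p]\leq p^{a+m}$. For $c\in K$ and an integer $j\ge0$ put
\[
\delta_K(c)=\dist(c,K^p),\qquad |c|_j=\begin{cases}|c|&\text{if }p\nmid j,\\ \delta_K(c)&\text{if }p\mid j.\end{cases}
\]
The distance from $\sum c_jT^j\in K\la T/\rho\ra$ to the set of $p$-th powers is $\max_j|c_j|_j\,\rho^j$.

We fix a nonprincipal ultrafilter $\U$ on $\mathbf N$. The \emph{ultraproduct} of analytic fields $K_n$ is the ring of bounded sequences modulo those with $\U$-limit of absolute values zero. It is a spherically complete field, written $K^\U$ if all $K_n=K$. For a normed ring $M$, let $\red M$ be the quotient of its unit ball by the elements of norm $<1$. Tensor products carry the tensor norm. A finite-dimensional normed space over a complete field has almost orthogonal bases, and orthogonal ones if the field is spherically complete. Hence $\red M\otimes_{\red R}\red M'\to\red(M\otimes_RM')$ is injective when $R$ is spherically complete.

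We quote five results.

\begin{enumerate}
\item[(Q1)] \cite{Kuh10, KK05}, \cite[\S6.3]{Tem10}. Let $B$ be the completion of a function field of transcendence degree $a$ over an algebraically closed analytic field $k'$, with $\rk(B/k')=a$. Then $B$ is defectless. It is finite and unramified over some $k'\{x_1,\dots,x_a\}$, where $|x_1|,\dots,|x_r|$ are independent modulo $|k'^\times|$ and $x_{r+1},\dots,x_a$ are units with algebraically independent residues.
\item[(Q2)] \cite[\S3.2]{Tem13}, based on \cite[Thm.\ 6.3.1]{Tem10}. Let $L$ be the completion of a separable function field in one variable over an analytic field $E$, with $\rk(L/E)=0$. Then there is a finite purely inseparable extension $E_1/E$ such that $LE_1=E_2\{z\}$ with $E_2/E$ finite. (A point of type 1 or 4 on a smooth curve lies in a split disc after such a base change.)
\item[(Q3)] \cite{Poi13, BY15}. The tensor norm on the tensor product of two valued extensions of an algebraically closed valued field is multiplicative.
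\item[(Q4)] (Tits; \cite[App.\ B]{CGP15}.) Let $G\neq1$ be a smooth connected unipotent group over an infinite field $\kappa$ of characteristic $p$. If $G$ is split, it contains a central $\Ga$. Otherwise it has a nontrivial commutative $p$-torsion wound quotient. Such a quotient is the kernel in $\Ga^n$ of an additive polynomial whose principal part $\sum a_iX_i^{q_i}$ has no nontrivial zero in $\kappa^n$.
\item[(Q5)] (Rentschler, Miyanishi, Kojima; Jung, van der Kulk; see \cite{Kur16}.) Over any field, a nontrivial action of $\Ga$ on the affine plane fixes a coordinate, and every automorphism of the plane is a product of affine and triangular ones.
\end{enumerate}

\section{Tubes and liftings}\label{sec:tubes}

Let $E$ be an analytic field with $[E:E^p]<\infty$. A $p$-basis $a=(a_1,\dots,a_e)$ of $E$ is \emph{$c$-orthogonal} if
\[
\Big|\sum_I g_I^pa^I\Big|\geq c^{-1}\max_I|g_I^pa^I|\qquad(g_I\in E,\ I\in\{0,\dots,p-1\}^e).
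\]
Every $p$-basis is $c$-orthogonal for some $c$.

\begin{Lemma}\label{lem:pbasis}
For every $c>1$ there is a $c$-orthogonal $p$-basis. Given $h\notin E^p$, we may take $a_1\in h+E^p$ with $|a_1|\leq c\,\delta_E(h)$.
\end{Lemma}

\begin{proof}
Choose successively $a_i\notin M=E^p(a_1,\dots,a_{i-1})$ with $|a_i|\leq(1+\eta)\dist(a_i,M)$. If $\beta$ has degree $<p$ over $M$, its conjugates are equidistant from $a_i$ and their mean lies in $M$. So $|a_i-\beta|\geq\dist(a_i,M)$, and hence $|a_i-\beta|\geq\max(|a_i|,|\beta|)/(1+\eta)$. Factoring a polynomial $\sum_{j<p} m_jX^j$ over $M$, we get $|\sum m_ja_i^j|\geq(1+\eta)^{1-p}\max|m_ja_i^j|$. Now take $\eta$ small.
\end{proof}

The next lemma is a quantitative form of the usual construction of coefficient fields from a $p$-basis.

\begin{Lemma}\label{lem:lift}
Let $a$ be a $c$-orthogonal $p$-basis of $E$, let $A$ be a $k$-algebra complete for a multiplicative norm, and let $\theta c^2<1$. Let $\tau\colon E\to A$ be a $k$-linear isometry with $\tau(1)=1$ and $\|\tau(gh)-\tau(g)\tau(h)\|\leq\theta|gh|$. Let $b_i\in A$ satisfy $\|b_i-\tau(a_i)\|\leq\theta|a_i|$. Then there is a $k$-algebra homomorphism $\sigma\colon E\to A$ with $\sigma(a_i)=b_i$ and $\|\sigma(g)-\tau(g)\|\leq\theta c^2|g|$.
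\end{Lemma}

\begin{proof}
For $q=p^n$, each $g\in E$ is uniquely $\sum g_I^qa^I$ with $I\in\{0,\dots,q-1\}^e$, and by induction $|g_I^qa^I|\leq c^q|g|$. Put $\sigma_n(g)=\sum\tau(g_I)^qb^I$. Then $\sigma_0=\tau$ and $\|\sigma_1(g)-\tau(g)\|\leq\theta c|g|$. Since
\[
(\sigma_{n+1}-\sigma_n)(g_I^qa^I)=(\sigma_1(g_I)-\tau(g_I))^qb^I,
\]
we have $\|\sigma_{n+1}(g)-\sigma_n(g)\|\leq(\theta c^2)^q|g|$. On a product of two terms of the form $g^qa^I$, the map $\sigma_n$ is multiplicative up to a relative error $\theta^q$. Thus $\|\sigma_n(gh)-\sigma_n(g)\sigma_n(h)\|\leq(\theta c^2)^q|gh|$, and $\sigma=\lim\sigma_n$ works.
\end{proof}

We say that $\sigma'$ is \emph{close} to $\sigma$ if $\|\sigma'(g)-\sigma(g)\|\leq\theta|g|$ for all $g$ and some $\theta<1$. The two lemmas have the following consequence. Let $\sigma\colon E\to A$ be an isometric homomorphism, and let $e\in A$ and $h\in E$ satisfy $\|e\|<\delta_E(h)$. Then
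\begin{equation}\label{eq:perturb}
\text{there is a homomorphism $\sigma'$ close to $\sigma$ with }\sigma'(h)\equiv\sigma(h)+e\bmod A^p.
\end{equation}
Call $f,f'\in E\smallsetminus E^p$ \emph{equivalent} if $\delta_E(f-f')<\delta_E(f)$. A homomorphism $E\to E$ close to the identity is an automorphism. So \eqref{eq:perturb} shows that \emph{equivalent elements give isomorphic analytic fields $E(f^{1/p})$ and $E(f'^{1/p})$}. Together with Krasner's lemma, this shows that every Abhyankar field is the completion of a function field as in (Q1).

Now let $K=E\{y\}$ with $\rk(K/E)=0$, and put $r_y=\dist(y,E^a)$. Assume that $y\notin E^a$. Then $|y-\alpha|>r_y$ for all $\alpha\in E^a$, because $\rk(K/E)=0$. For $\rho>r_y$ let $\mathbf B(\rho)$ be the closed ball of radius $\rho$ about $y$ in the completion of $K^a$, and let $D(\rho)$ be the least degree over $E$ of an element of $\mathbf B(\rho)\cap E^a$. A nonzero polynomial over $E$ has no zero in $\mathbf B(\rho)$ once $\rho$ is near $r_y$.

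\begin{Definition}
The element $y$ has \emph{infinite depth} over $E$ if $D(\rho)$ is unbounded. Otherwise, and also when $y\in E^a$, it has \emph{finite depth}. It is \emph{split} if $\dist(y,E)=r_y>0$.
\end{Definition}

The following is a version of the theory of key polynomials \cite{Vaq07}. A \emph{tube of degree $D$} consists of radii $r_y<\rho<\rho_1$ with $D(\rho)=D(\rho_1)=D$, and an element $\alpha\in\mathbf B(\rho)$ of degree $D$. Let $A$ be the completion of $E[Y]$ for the supremum norm on $\mathbf B(\rho)$. Increasing $\rho$ slightly, we always arrange that the minimal polynomial of $\alpha$ has a $k^\times$-multiple $T$ with $\|T\|=1$. Put $E'=E(\alpha)$, and define $\tau\colon E'\to A$ by $\tau(g(\alpha))=g(Y)$ for $\deg g<D$. Tubes exist with $\rho_1$ arbitrarily near $r_y$.

\begin{Lemma}\label{lem:tube}
Fix $\theta$ with $\rho/\rho_1<\theta<1$.
\begin{enumerate}
\item $\|\sum\tau(g_i)T^i\|=\max|g_i|$ for $g_i\in E'$.
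\item There is a homomorphism $\sigma\colon E'\to A$ with $\sigma(g)(\alpha)=g$, such that $\sigma(g)$ and $\tau(g)$ both differ from the constant $g$ by at most $\theta|g|$ on $\mathbf B(\rho)$.
\item For this $\sigma$, and for any homomorphism close to it, $A=\sigma(E')\la T\ra$. Evaluating at $y$ and identifying $E'$ with its image, we get $K=E'\{T(y)\}$.
\item If $g\in E[Y]$ has no zero in $\mathbf B(\rho_1)$, then $\|g-\sigma(g(\alpha))\|<|g(\alpha)|$. In particular $E[y]$ is dense in $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A polynomial $g$ without zeros in $\mathbf B(\rho_1)$ differs from $g(\alpha)$ by at most $(\rho/\rho_1)|g(\alpha)|$ on $\mathbf B(\rho)$. This applies to all nonzero $g$ of degree $<D$. Since $T$ has a zero in $\mathbf B(\rho)$, we have $\|\sum g_iT^i\|=\max|g_i|$ for constants $g_i$, and (1) follows. For (2), apply Lemma \ref{lem:lift} with $b_i=\tau(a_i)$ and $c$ near $1$. Each $\sigma_n$ in its proof is a section of evaluation at $\alpha$. The map $\sum g_iT^i\mapsto\sum\sigma(g_i)T^i$ differs from the bijective isometry given by (1) by an operator of norm $<1$, which proves (3). The inequality in (4) follows from the first sentence and (2), and it shows that $g$ is a unit of $A$.
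\end{proof}

\begin{Lemma}\label{lem:finite}
Suppose $y\notin E^a$ has finite depth, take a tube of maximal degree $D$, and put $w=T(y)$. Then $w\in E'$ or $w$ is split over $E'$. More precisely, let $\alpha'$ run through elements of degree $D$ with $|y-\alpha'|\to r_y$, and let $T'$ be the multiple of the minimal polynomial of $\alpha'$ with the same leading coefficient as $T$. Then
\[
T'=(T-t')(1+e)\quad\text{with }t'\in E',\ \|e\|\leq\theta,\qquad\text{and}\qquad|w-t'|\to r_w=\dist(w,E'^a).
\]
\end{Lemma}

\begin{proof}
We have $T'=T+\tau(g)$, and evaluation at $\alpha'$ gives $|g|\leq1$. So $T'$ differs from $T+\sigma(g)$ by at most $\theta$, which gives the factorization. Let $\beta\in E'^a$ have minimal polynomial $G$. Evaluating $G(T)\in A$ at $\alpha'$ gives an element of absolute value $|G(t')|$. Approximating $G(T)$ by polynomials in $Y$, we see that $|G(t')|=|G(w)|$ eventually if $G(w)\neq0$, and that $|G(t')|\to0$ otherwise. If $|w-\beta|<|w-t'|$, then comparing the factors of $G$ gives $|G(w)|<|G(t')|=|w-t'|^{\deg G}$. Hence $\limsup|w-t'|\leq|w-\beta|$ for every $\beta$.
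\end{proof}

\section{The degree of an inseparable extension}\label{sec:degree}

In this section $K$ is simple of type $(a,m)$ and $f\in K\smallsetminus K^p$. We put $\delta=\delta_K(f)$ and $L=K(f^{1/p})$. We may replace $f$ by an equivalent element, or multiply it by an element of $k^\times$, without changing the isomorphism class of $L$.

Let $K=E\{y\}$ be a presentation with $r_y>0$. The substitution $y\mapsto y+s$ is isometric on $E[y]$, so it extends to an isometric homomorphism $\Phi\colon K\to K\la s/r_y\ra$. Write $\Phi(f)=\sum f_js^j$. Since $\Phi$ preserves $p$-th powers,
\begin{equation}\label{eq:cauchy}
|f_j|_j\,r_y^j\leq\delta\quad\text{for all }j\geq0.
\end{equation}

\begin{Definition}
The \emph{degree} of $f$ in the presentation is the largest $j$ for which \eqref{eq:cauchy} is an equality. If $r_y=0$ the degree is $0$.
\end{Definition}

Equivalent elements have the same degree.

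\begin{Lemma}\label{lem:normal}
Let $K=E\{w\}$ with $w$ split, and let $f$ have degree $N$.
\begin{enumerate}
\item $\delta_K=\delta_E$ on $E$.
\item $f$ is equivalent to $P(w)$, where $P\in E[W]$ has degree $N$ and its leading coefficient $a_N$ satisfies $|a_N|_N\,r_w^N=\delta$.
\item Let $\eta>0$. If $\varphi\in E$ and $|w-\varphi|$ is near enough to $r_w$, then $P$ is congruent modulo $p$-th powers to $\sum_{j\leq N}b_j(W-\varphi)^j$ with $|b_j||w-\varphi|^j\leq(1+\eta)\delta$.
\item Either $N\leq1$ or $p\mid N$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $h\in E[W]$ we have $|h(\varphi)|=|h(w)|$ when $|w-\varphi|$ is near $r_w$. Applying this to $h-g^p$ with $g\in E[W]$ gives $\limsup\delta_E(h(\varphi))\leq\delta_K(h(w))$, which proves (1). We may assume that $f$ is a polynomial in $w$. Expand it at $\varphi$ and apply these remarks to its Taylor coefficients. Modulo $p$-th powers, the terms of degree $>N$ become smaller than $\delta$, and the others become at most $(1+\eta)\delta$. This gives (2) and (3). If $N\geq2$ and $p\nmid N$, then every root of $P'$ is farther than $r_w$ from $w$. So $|P'(w)|r_w>|a_N|r_w^N=\delta$, contradicting \eqref{eq:cauchy}.
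\end{proof}

When $p\mid N$, we may replace $w$ by $w-\varphi$ with $|w-\varphi|$ near $r_w$, and then replace $a_N$ by a given equivalent element of $E$. This changes $f$ only by an equivalence. We will do so twice.

\begin{Lemma}\label{lem:compare}
In the situation of Lemma \ref{lem:finite}, suppose $w$ is split. Let $n$ and $N$ be the degrees of $f$ in $E\{y\}$ and in $E'\{w\}$. Then $N\leq\max(n,1)$.
\end{Lemma}

\begin{proof}
We may assume that $p\mid N$ and $N>0$. Lemma \ref{lem:finite} shows that $r_y>0$. Let $\Phi$ be the map attached to $E\{y\}$. By Lemma \ref{lem:tube}(2), $\|\Phi(g)-g\|\leq\theta|g|$ for $g\in E'$.

For $t\in E'$ put $q_t=\Phi(w-t)-(w-t)$, so that $\|q_t\|\leq|w-t|$. Let $\alpha',T',t'$ be as in Lemma \ref{lem:finite}, and put $\rho'=|y-\alpha'|$. The polynomial $T'(y+s)-T'(y)$ has degree $D$, and has norm at least $|T'(y)|$ on $|s|\le\rho'$. Its norm on $|s|\leq r_y$ is therefore at least $(r_y/\rho')^D|T'(y)|$. By the factorization of $T'$, it follows that $\|q_{t'}\|\to r_w$.

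Fix $t_0$ with $\theta|w-t_0|<r_w$. If $|w-t|\leq|w-t_0|$, then $\|q_t-q_{t_0}\|\leq\theta|w-t_0|<r_w$. Hence $\|q_{t_0}\|=r_w$. Truncate $q_{t_0}$ after its last term of norm $r_w$. We obtain a polynomial $q$ of some degree $l\geq1$ and a constant $\theta_1\in[\theta,1)$ with $\|q_t-q\|\leq\theta_1r_w$ for all such $t$.

Apply Lemma \ref{lem:normal}(3) with $\varphi=t$ and $\theta_1(1+\eta)<1$. Modulo $p$-th powers and an error of norm $<\delta$,
\[
\Phi(f)\equiv\sum_{j\leq N}b_j(w-t+q)^j .
\]
The coefficient of $s^{Nl}$ on the right is $b_N$ times the $N$-th power of the leading coefficient of $q$. Since $\delta_K(b_N)r_w^N=\delta$, it gives equality in \eqref{eq:cauchy}. Thus $n\geq Nl$.
\end{proof}

\begin{Lemma}\label{lem:tame}
If $f$ is equivalent to a polynomial of degree $<p$ in some presentation $K=E\{y\}$, then $L$ is simple.
\end{Lemma}

\begin{proof}
We may assume $f$ is that polynomial. If it is constant, then $L=E(f^{1/p})\{y\}$. Otherwise $L$ has degree $<p$ over $K_0=E\{f^{1/p}\}$, so $L/K_0$ is tame. We may assume that $K_0/E$ is infinite. Then $L$ lies in a field obtained from $K_0$ by adjoining the roots of a monic polynomial with separable reduction, together with roots of order prime to $p$ of finitely many elements. This field does not change when the coefficients and radicands are multiplied by principal units. By Lemma \ref{lem:tube}(4) we may take all of them in $E'$, for a suitable tube with $K_0=E'\{T\}$. So $L\subset K_0M$ with $M/E'$ finite Galois, and $L=M_1\{T\}$ for a subextension $M_1$ of $M/E'$.
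\end{proof}

\begin{Proposition}\label{prop:infinite}
If $K$ has a presentation of infinite depth, then it has a presentation in which $f$ is equivalent to a polynomial of degree $<p$. In particular, $L$ is simple.
\end{Proposition}

\begin{proof}
Let $y$ have infinite depth over $E$. We may assume $f\in E[Y]$. Take a tube of degree $D>\deg f$, and write $f=\sum\sigma(f_i)T^i$ in $A$. Put $\lambda=\max_{i\geq1}|f_i|_i$, computed in $E'$. If $\lambda<\delta_{E'}(f_0)$, then by \eqref{eq:perturb} we have $f\equiv\sigma'(f_0)\bmod A^p$ for some $\sigma'$ close to $\sigma$. So $f$ is equivalent to a constant in the presentation $\sigma'(E')\{T(y)\}$.

Suppose $\lambda\geq\delta_{E'}(f_0)$. Then $\lambda>0$, since $f\notin K^p$. Choose $g\in E'$ with $|f_0-g^p|\leq(1+\eta)\lambda$, where $\theta(1+\eta)<1$. The polynomial $h=f-\tau(g)^p$ has degree $<pD$. Hence
\[
h=\sum_{i<p}\tau(h_i)T^i=\sum_{i<p}\sigma(h_i)T^i+e,\qquad h_0=f_0-g^p,\quad\|e\|\leq\theta\|h\|.
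\]
For $1\leq i<p$ the coefficient of $T^i$ in $h$ is $\sigma(f_i)$, so $|h_i|\leq\max(\lambda,\theta\|h\|)$. It follows that $\|h\|\leq(1+\eta)\lambda$ and $\|e\|<\lambda$. Consequently $|f_i|_i<\lambda$ for $i\geq p$, and $\lambda$ is attained at an index between $1$ and $p-1$. Let $n$ be the largest such index. Then $h=P(T)+e_1$ with $\deg P=n$ and $\|e_1\|=\varepsilon\lambda$ for some $\varepsilon<1$.

We remove $e_1$ by Newton's method. Since $p\nmid n$, Weierstrass division gives $e_1=P'v+P_1$ with $\|v\|\leq\varepsilon$, $\deg P_1<n-1$ and $\|P_1\|\leq\varepsilon\lambda$. In the coordinate $T+v$, the series $h$ equals the polynomial $P+P_1$ up to an error of norm at most $\varepsilon^2\lambda$. Iterating, we find a coordinate $T_\infty$ with $A=\sigma(E')\la T_\infty\ra$ in which $h$ is a polynomial of degree $n$. The last assertion is Lemma \ref{lem:tame}.
\end{proof}

\section{Exchanging the variable}\label{sec:exchange}

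This section treats a split variable lying over a variable of infinite depth. We begin with a bound for the order of a polynomial modulo $p$-th powers. Such orders go back to Giraud \cite{Gir83} and Moh \cite{Moh87}.

Let $\kappa$ be a field with a finite $p$-basis $u_1,\dots,u_e$, and let $T_0,X_0$ lie in an extension $\kappa_1$ of $\kappa$. The substitution $u_i\mapsto u_i+s_i$, $X\mapsto X_0+s_0$, $T\mapsto T_0+z$ defines a \emph{Taylor expansion}
\[
\kappa[T,X]\to\kappa_1[[s_0,\dots,s_e,z]].
\]
Its coefficients are the values at $(T_0,X_0)$ of the Hasse derivatives $\partial^I$ with respect to $u$, $X$ and $T$. The \emph{order} of a polynomial is the order of its expansion.

\begin{Lemma}\label{lem:order}
Let $N$ be a positive multiple of $p$, and let $\bar f=\bar a(T)X^N+g(T,X)$, where $\deg\bar a<p$ and $g$ has total degree $<N$. Assume that $\bar f$ is not a $p$-th power, and that $T_0\notin\kappa$ and $X_0\notin\kappa$.
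\begin{enumerate}
\item $(\partial^I\bar f)(T_0,X_0)\neq0$ for some $I\not\equiv0\bmod p$ with $|I|<N$.
\item There is $j<N$ prime to $p$ such that, for generic $\alpha_i,\beta_i$, the substitution $s_i=\alpha_iz+\beta_iz^2$ turns the expansion of $\bar f$ into a series with a nonzero term in $z^j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A nonzero polynomial of total degree $n$ has order at most $n$. If it lies in $\kappa[X]$, its order is at most $n/2$. Indeed, a monic irreducible factor vanishing at $X_0$ has degree at least $2$, and it has order $1$ because one of its first derivatives is nonzero of smaller degree.

Suppose (1) fails. For $I\not\equiv0$ we have $\partial^J\partial^I=\binom{I+J}{I}\partial^{I+J}$, and the binomial coefficient vanishes if $I+J\equiv0\bmod p$. So $\partial^I\bar f$ has order at least $N-|I|$. In particular $\partial_X\bar f=0$, since its degree is $<N-1$. Thus $\bar f\in\kappa[T,X^p]$.

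Assume first that $\bar a\in\kappa$. Then $\partial_T\bar f=0$ for the same reason, so $\bar f\in\kappa[T^p,X^p]$, and some $G=\partial_{u_i}\bar f$ is nonzero. For $j\geq1$ the polynomial $\partial_T^jG$ has degree at most $N-p-j$ and order at least $N-1-j$, so it is zero. Hence $G\in\kappa[X]$ and $N-1\leq N/2$. Therefore $N=p=2$ and $\bar f=\bar aX^2+g_0$ with $g_0\in\kappa$. Moreover $d\bar a\neq0$, $X_0^2\in\kappa$ and $dg_0=X_0^2\,d\bar a$. It follows that $g_0\in\kappa^2(\bar a)$ and $X_0^2=\partial g_0/\partial\bar a\in\kappa^2$. This contradicts $X_0\notin\kappa$.

Now assume $n=\deg\bar a\geq1$, and put $G=\partial_T^n\bar f$. For $j\geq1$ the polynomial $\partial_T^jG$ has degree $<N-n-j$ and order at least $N-n-j$, so it is zero. Hence $G\in\kappa[X^p]$ has degree $N$, and $N-n\leq N/2$. This forces $N=p$ and $G=c(X^p-\psi)$, with $\psi=X_0^p\notin\kappa^p$. Then $G$ has order $1$, so $n=p-1$. Write $\partial_T^{p-2}\bar f=-TG+G_1$ with $G_1\in\kappa[X^p]$, and choose $i$ with $\partial_{u_i}\psi\neq0$. The vanishing of $\partial_{u_i}\partial_T^{p-2}\bar f$ at $(T_0,X_0)$ reads
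\[
T_0\,c\,\partial_{u_i}\psi+(\partial_{u_i}G_1)(X_0)=0 .
\]
The second term lies in $\kappa$, so $T_0\in\kappa$, a contradiction.

(2) Delete from the expansion the monomials whose exponents are all divisible by $p$. They only contribute to powers of $z^p$. Let $H$ be the lowest form that remains, of degree $j_0<N$. If $p\nmid j_0$, take $j=j_0$. If $p\mid j_0$, each monomial of $H$ has at least two exponents prime to $p$, so some $\partial H/\partial s_i$ is nonzero. The coefficient of $z^{j_0+1}$ is $\sum\beta_i(\partial H/\partial s_i)(\alpha,1)$ plus a polynomial in $\alpha$. Take $j=j_0+1\leq N-p+1$.
\end{proof}

\begin{Proposition}\label{prop:exchange}
Let $K=E\{w\}$ be a presentation of a field of type $(a,m)$, where $m\geq2$ and $w$ is split. Suppose that $f$ has degree $N>0$ with $p\mid N$. Assume that $E$ is simple and that all its presentations have infinite depth. Then $K$ has a presentation of infinite depth, or a presentation in which $f$ has degree $<N$.
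\end{Proposition}

\begin{proof}
\emph{Step 1: normalization.} Apply Proposition \ref{prop:infinite} to $E$ and the leading coefficient $a_N$ of Lemma \ref{lem:normal}. We get a presentation $E=F\{y\}$, again of infinite depth, for which we may assume
\[
f=P(y,w),\qquad P=\sum_{j\leq N}a_j(Y)W^j\in F[Y,W],\qquad\deg a_N<p,\qquad\delta_E(a_N(y))\,r_w^N=\delta .
\]
Choose $D$, larger than all $\deg a_j$, that is the value of $D(\rho)$ on some interval. Put
\[
\rho_0=\inf\{|y-\alpha|:[F(\alpha):F]\leq D\}>0,\qquad\rho_*=\inf\{|w-\varphi(y)|:\varphi\in F[Y],\ \deg\varphi<D\}\geq r_w .
\]

\emph{Step 2: the case $\rho_*=r_w$.} Take a tube of degree $D$, so that $E=F'\{T\}$. Choose $\varphi_0$ of degree $<D$ such that $\xi=w-\varphi_0(y)$ satisfies $\theta|\xi|<r_w$. If $\varphi$ of degree $<D$ approximates $w$ better, then $(\varphi-\varphi_0)(y)$ is within $\theta|\xi|$ of $F'$. Hence $\dist(\xi,F')=r_w=\dist(\xi,E^a)$.

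We claim that $T$ has infinite depth over $F'\{\xi\}$. A monic polynomial $G$ over this field has a root at distance $<\rho$ from $T$ if and only if $|G(T)|<|(\partial^iG)(T)|\rho^i$ for some $i\geq1$. We may take its coefficients in $F'[\xi]$. The inequality persists when $\xi$ is replaced by an element of $F'$ at distance near $r_w$ from $\xi$. So finite depth over $F'\{\xi\}$ would imply finite depth over $F'$, which is excluded. Thus $K=F'\{\xi\}\{T\}$ is a presentation of infinite depth.

\emph{Step 3: a limit polynomial.} Assume from now on that $\rho_*>r_w$. Take tubes of degree $D$ with radii $\rho^{(n)}\to\rho_0$ and a common $\theta<1$. Denote their data by $A_n,F_n,\tau_n,\sigma_n$ and $T$. Choose $\varphi_n$ of degree $<D$ and $d_n\in k$ with $|w-\varphi_n(y)|\leq|d_n|\to\rho_*$, and put $X=(W-\varphi_n)/d_n$. Evaluation at $(y,w)$ is a contraction $A_n\la X\ra\to K$.

For $j<N$, the coefficient of $X^j$ in $P$ has degree $<(N-j)D$ in $Y$. Indeed, $a_N$ contributes only when $p\mid N-j$, and then in degree at most $p-1+(N-j)(D-1)$. The other $a_i$ contribute in degree $<D+(N-1-j)(D-1)$.

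Let $\mathcal V_n$ be the space of polynomials $\sum_{j\leq N/p}b_j(Y)X^j$ with $\deg b_j<(N/p-j)D$ for $j<N/p$ and $\deg b_{N/p}<D$. Choose $b_n\in\mathcal V_n$ minimizing $\|P-b_n^p\|$ up to a factor $1+1/n$. Let $h_n$ be a $k^\times$-multiple of $P-b_n^p$ with $\|h_n\|\leq1$ and $\|h_n\|\to1$. The coefficient of $X^N$ shows that $\|P-b_n^p\|\geq\delta(\rho_*/r_w)^N$. So there is $\theta_0<1$ with
\begin{equation}\label{eq:margin}
\delta_n:=\delta_K(h_n(y,w))\leq\theta_0\quad\text{for large }n.
\end{equation}
By the degree bounds, $h_n=\sum\tau_n(g_{ijn})T^iX^j$, where either $i+j<N$, or $j=N$ and $i<p$. Replacing $\tau_n$ by $\sigma_n$ changes this sum by at most $\theta$.

Let $\kappa$ be the residue field of the ultraproduct of the $F_n$. The sequence $(h_n)$ reduces to a polynomial $\bar f\in\kappa[T,X]$ of the shape considered in Lemma \ref{lem:order}. It is not a $p$-th power. Otherwise its $p$-th root would lift through $\tau_n$ to $\mathcal V_n$, and would improve $b_n$ by a fixed factor for $\U$-almost all $n$.

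The maps $\sigma_n$ embed $\kappa$ into the residue field $\kappa_1$ of $K^\U$. Let $T_0,X_0\in\kappa_1$ be the residues of the values of $T$ and $X$ at $(y,w)$. If $X_0\in\kappa$, then some $\varphi_n+d_n\tau_n(g)$ is closer than $\rho_*$ to $w$, which is absurd. If $T_0\in\kappa$, then for $\U$-almost all $n$ some $G=T-\tau_n(g)$ has $|G(y)|\leq\theta_1$, with $\theta_1<1$ fixed. But $G$ has degree $D$, so its roots are at distance at least $\rho_0$ from $y$. This gives $1\leq\|G\|\leq(\rho^{(n)}/\rho_0)^D|G(y)|$, which is false for large $n$. So $T_0,X_0\notin\kappa$.

\emph{Step 4: the new presentation.} Choose $c_n$-orthogonal $p$-bases $(u_{in})_{1\le i\leq e}$ of $F_n$ with $1\leq|u_{in}|\leq c_n$ and $c_n\to1$. They reduce to a $p$-basis of $\kappa$. Choose $\lambda_n\in k$ with $|\lambda_n|c_n^2<1$ and $|\lambda_n|\to1$, and let $\bar\lambda\neq0$ be the residue of $(\lambda_n)$. Let $\gamma_i=\mu_iT+\nu_iT^2$ for $0\leq i\leq e$, with $\mu_i,\nu_i\in k^\circ$ still to be chosen. Lemma \ref{lem:lift} gives $\sigma_n'$ close to $\sigma_n$ with
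\[
\sigma_n'(u_{in})=\sigma_n(u_{in})-\lambda_n\gamma_i(T).
\]
Put $\xi_n=X-\lambda_n\gamma_0(T)$. Then $A_n\la X\ra=\sigma_n'(F_n)\la\xi_n,T\ra$. This yields a presentation $K=E_n\{T(y)\}$, where $E_n$ is topologically generated by the images of $\sigma_n'(F_n)$ and $\xi_n$. Its radius $r_n$ is at most $1$, and we may assume $r_n>0$.

Substituting $T(y)+z$ for $T$, with $\sigma_n'(F_n)$ and $\xi_n$ held fixed, defines a homomorphism $A_n\la X\ra\to K[[z]]$ whose coefficients are contractions. It sends $h_n$ to the series $\sum h_{nj}z^j$ that defines the degree in the new presentation. In the limit these maps induce a homomorphism $\kappa[T,X]\to\kappa_1[[z]]$. A homomorphism from $\kappa$ that lifts the inclusion is determined by its values on a $p$-basis. So the induced map is the Taylor expansion followed by
\[
s_i=\bar\lambda\big((\bar\mu_i+2\bar\nu_iT_0)z+\bar\nu_iz^2\big).
\]
The residue field of $k$ is infinite. By Lemma \ref{lem:order}(2) we can therefore choose $\mu_i,\nu_i$ so that $\lim_\U|h_{nj}|=1$ for some $j<N$ prime to $p$.

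By \eqref{eq:cauchy}, $|h_{nj}|r_n^j\leq\delta_n$. In view of \eqref{eq:margin}, $\lim_\U r_n<1$. So for $\U$-almost all $n$ and every $l\geq N$,
\[
|h_{nl}|\,r_n^l\leq r_n^{j+1}\leq\delta_nr_n/|h_{nj}|<\delta_n .
\]
Thus $f$ has degree $<N$ in the presentation $E_n\{T(y)\}$.
\end{proof}

\section{Split towers and unipotent groups}\label{sec:towers}

The goal of this section is the following result.

\begin{Proposition}\label{prop:tower}
Let $F$ be an Abhyankar field, or let $F=k\{u\}$ with $u$ split over $k$. Let $E=F$, or let $E=F\{y\}$ with $y$ split. Let $K=E\{w\}$ with $w$ split, and assume that $\rk(K/k)=\rk(F/k)$. Suppose that $f$ has degree $N>0$ with $p\mid N$. Then $f$ is equivalent to a polynomial of degree at most $1$ in $\ell$, where $K=F\{\xi\}\{\ell\}$ in the second case and $K=F\{\ell\}$ in the first.
\end{Proposition}

We write the proof for $E=F\{y\}$. When $E=F$, one omits $y$, $\xi$ and Lemma \ref{lem:bounded}, and $w$ replaces $y$ in the first paragraph of the proof of Lemma \ref{lem:split}.

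Apply Lemma \ref{lem:normal} to $f$, and then to $a_N\in E$. We may assume that $f=P(y,w)$ with $P=\sum_{j\leq N}a_j(Y)W^j\in F[Y,W]$. We may also assume that $a_N$ has degree $n_0$, with leading coefficient $a_*$ satisfying $|a_*|_{n_0}r_y^{n_0}=\delta_E(a_N(y))=\delta r_w^{-N}$.

\begin{Lemma}\label{lem:bounded}
The distance $\rho_n$ from $w$ to the polynomials of degree at most $n$ in $F[y]$ equals $r_w$ for large $n$.
\end{Lemma}

\begin{proof}
We have $\rho_n\to r_w$. If the lemma fails, there is $n\geq\max\deg a_j$ with $r_w<\rho_{n+1}<\rho_n$. Choose $\varphi$ of degree $n+1$ with $|w-\varphi|<\rho_n$, and let $\beta$ be its leading coefficient. Subtracting $\beta(y-y_0)^{n+1}$ for $y_0\in F$ shows that $|\beta|r_y^{n+1}\geq\rho_n$. Choose $\varphi'$ of degree at most $n$ with $\rho'=|w-\varphi'|$ very near $\rho_n$, and put
\[
h=P(y,\varphi')-a_N\cdot(\varphi'-\varphi)^N\in F[y].
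\]
Expand $P(y,\varphi')$ in powers of $\varphi'-w$. By \eqref{eq:cauchy}, the terms of index $<N$ are within $\delta(\rho'/r_w)^{N-1}$ of $K^p$. The remaining part of $h$ is $a_N$ times the $p$-th power of an element of absolute value at most $|w-\varphi|\rho'^{N/p-1}$. So $\delta_K(h)<\delta(\rho_n/r_w)^N$.

On the other hand, $P(y,\varphi')$ has degree at most $n_0+Nn$. So $h$ has degree $n_0+N(n+1)$ and leading coefficient $\pm a_*\beta^N$. Applying \eqref{eq:cauchy} to $h\in F\{y\}$ gives $\delta_E(h)\geq\delta(\rho_n/r_w)^N$. This contradicts Lemma \ref{lem:normal}(1).
\end{proof}

\subsection*{Auxiliary fields}
Choose $t_1,\dots,t_l\in k^\U$ whose absolute values are independent modulo $|k^\times|$. Choose them so that the divisible group they generate together with $|k^\times|$ contains $|F^\times|$, $r_y$, $r_w$ and $\delta$, and also $r_u$ if $F=k\{u\}$. If $F=k\{u\}$, let $u_\infty\in k^\U$ be the class of a sequence $u_n\in k$ with $|u-u_n|\to r_u$. Let $k_1\subset k^\U$ be the completed algebraic closure of the field generated over $k$ by the $t_i$ and, in that case, $u_\infty$. Put $R'=F^\U$, and let $B\subset R'$ be the closure of $Fk_1$.

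If $F$ is Abhyankar, then $B$ is Abhyankar over $k_1$ and $\rk(B/k_1)=\rk(F/k)$. If $F=k\{u\}$, then $B=k_1\{u-u_\infty\}$ carries a Gauss norm and $\rk(B/k_1)=1$. In both cases $|B^\times|=|k_1^\times|=:\Gamma$. Counting the generators of $k_1$ gives, inside $K^\U$,
\begin{equation}\label{eq:rank}
\rk(Kk_1/k_1)=\rk(B/k_1).
\end{equation}

Let $\kappa_0\subset\kappa$ be the residue fields of $k_1$ and $B$. By Kaplansky's theorem, $k_1$ embeds in the Hahn field $C=\kappa_0((\Gamma))$, compatibly with a coefficient field. By (Q1) and Hensel's lemma, $B=k_1\widehat\otimes_{\kappa_0}\kappa$. So $R=\kappa((\Gamma))$ is an immediate, spherically complete extension of $B$.

Since $B$ is defectless, each finite extension of $B$ has an orthogonal basis, and $R\otimes_BB^a$ is a valued field. By (Q3), the norm on $R\otimes_B\Omega$ is multiplicative for every valued extension $\Omega$ of $B$. Taking $\Omega=R^a$ shows that $S=\red(R\otimes_BR)$ is a geometrically integral $\kappa$-algebra.

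We will apply $B$-linear functionals $\lambda$, with $\lambda(1)=1$ and norm arbitrarily near $1$, to one factor of a tensor. They exist on every finite-dimensional subspace of $R$ containing $1$. A first consequence is that, for $c\in R$,
\begin{equation}\label{eq:descent}
\|c\otimes1-1\otimes c\|<\rho\quad\Longrightarrow\quad\dist(c,B)<\rho .
\end{equation}

The next lemma is an optimal approximation property in the spirit of \cite{DK02}.

\begin{Lemma}\label{lem:additive}
Let $\Pi$ be an additive polynomial over $\kappa$ whose principal part $\Pi_0=\sum a_iX_i^{q_i}$ has no nontrivial zero in $\kappa^n$. If $c\in R^n$ and $\Pi(c)\in B+R^\circ$, then $c\in(B+R^\circ)^n$.
\end{Lemma}

\begin{proof}
Choose $\psi\in k_1\otimes_{\kappa_0}\kappa$ with $|\Pi(c)-\psi|\leq1$. Write $t^{-\varepsilon}$ for the Hahn monomial of absolute value $\exp(\varepsilon)$, and expand $\psi=\sum\psi_\varepsilon t^{-\varepsilon}$ and $c_i=\sum c_{i,\varepsilon}t^{-\varepsilon/q_i}$. The $\psi_\varepsilon$ span a finite-dimensional $\kappa_0$-space. Let $q=\max q_i$. By the hypothesis on $\Pi_0$, there are $\kappa^q$-linear maps $\Lambda_i\colon\kappa\to\kappa$ with $\Lambda_i(\Pi_0(x))=x_i^{q_i}$ for all $x\in\kappa^n$. Let $a_{jq'}$ be the coefficient of $X_j^{q'}$ in $\Pi$. For $\varepsilon>0$ we obtain
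\begin{equation}\label{eq:recursion}
c_{i,\varepsilon}^{q_i}=\Lambda_i\Big(\psi_\varepsilon-\sum_j\sum_{q'<q_j}a_{jq'}\,c_{j,\varepsilon q_j/q'}^{q'}\Big).
\end{equation}
The indices $\varepsilon q_j/q'$ are at least $p\varepsilon$, and all coefficients vanish for large $\varepsilon$.

Let $v$ run through the prime divisors of a normal projective model of $\kappa/\kappa_0$. Each $\Lambda_i$ is a rational endomorphism of a Frobenius direct image of the structure sheaf. So it preserves the local ring of $v$ for almost all $v$, and it lowers each $v$ by a bounded amount. Descending induction in \eqref{eq:recursion} shows that $v(c_{i,\varepsilon})\geq0$ for all $v$ outside a fixed finite set. For each remaining $v$, a bound $M$ on the pole orders of the $c_{j,\varepsilon'}^{q_j}$ with $\varepsilon'\geq p\varepsilon$ gives a bound $M/p+n_v$ at $\varepsilon$, with $n_v$ constant. So these pole orders are bounded. Hence the $c_{i,\varepsilon}$ with $\varepsilon>0$ lie in a finite-dimensional $\kappa_0$-space $H$.

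Thus $|\Pi(b)-\psi|\leq1$ has a solution $b\in(C\otimes H)^n$. In a basis of $\kappa$ over $\kappa_0$ this is a finite system of polynomial inequalities over $k_1$. By model completeness of algebraically closed valued fields, it has a solution $b\in(k_1\otimes H)^n$. Then $|\Pi(c-b)|\leq1$. If $M=\max|c_i-b_i|^{q_i}$ were larger than $1$, the hypothesis on $\Pi_0$ would give $|\Pi(c-b)|=M$. So $c-b\in(R^\circ)^n$.
\end{proof}

\subsection*{Centered coordinates}
By Lemma \ref{lem:bounded} there are $y_n\in F$, and $\varphi_n\in F[Y]$ of degree at most some $n_1\geq1$, such that $|y-y_n|$ decreases to $r_y$ and $|w-\varphi_n(y)|$ decreases to $r_w$. Fix $\pi_y,\pi_w,\pi_z\in k_1$ of absolute values $r_y,r_w,\delta^{1/p}$.

Let $\Omega$ be $R$ or $R'$. Since $\Omega$ is spherically complete, we can make three successive choices.
\begin{enumerate}
\item Choose $c\in\Omega$ with $|c-y_n|\leq|y-y_n|$ for all $n$, and put $s=(Y-c)/\pi_y$. The Gauss norm in $s$ restricts on $F[Y]$ to the absolute value at $y$.
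\item Choose $\varphi\in\Omega[Y]$ of degree at most $n_1$ with $\|\varphi-\varphi_n\|\leq|w-\varphi_n(y)|$ for all $n$, and put $X=(W-\varphi)/\pi_w$. The Gauss norm in $s,X$ restricts on $F[Y,W]$ to the absolute value at $(y,w)$.
\item As $F[y,w]$ is dense in $K$, the distance from $P$ to the $p$-th powers of $\Omega[s,X]$ is at most $\delta$. It is attained coefficient by coefficient. So there is $b\in\Omega[s,X]$ with $\|P-b^p\|\leq\delta$, and we may take its degree at most that of $P$ for the weights $(1,n_1)$. Put $Z'=(Z-b)/\pi_z$.
\end{enumerate}
The restriction claims hold because, in the Taylor expansion of a nonzero polynomial at $y_n$ or at $\varphi_n$, the constant term strictly dominates for large $n$.

The polynomial $(Z^p-P)/\pi_z^p$ has integral coefficients in $s,X,Z'$. Denote its reduction by $Z'^p-\bar f$ when $\Omega=R$, and by $Z'^p-\bar f'$ when $\Omega=R'$.

Let $\mathbf T$ be the unipotent algebraic group of substitutions
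\[
(s,X,Z')\mapsto(s+\alpha,\ X+\beta(s),\ Z'+\gamma(s,X))
\]
with the above bounds on the degrees of $\beta$ and $\gamma$. Over $R\otimes_BR$ or $R'\otimes_BR$, the centered coordinates coming from the two factors differ by an element of $\mathbf T$. By (1)--(3) and multiplicativity of the norm, its coefficients have norm at most $1$. Reducing, we obtain
\[
g\in\mathbf T(S),\qquad g'\in\mathbf T(S'),\quad\text{where }S'=\red(R'\otimes_BR).
\]
The element $g$ preserves $Z'^p-\bar f$, because $R$ and $B$ have the same residue field. The element $g'$ identifies $Z'^p-\bar f$ with $Z'^p-\bar f'$. Over triple tensor products these elements satisfy $g_{13}=g_{12}g_{23}$ and $g'_{13}=g'_{12}g_{23}$.

Let $G\subset\mathbf T_\kappa$ be the schematic image of $g$. It is geometrically integral. Since $S\otimes_\kappa S$ embeds in $\red(R\otimes_BR\otimes_BR)$, the first relation shows that $G$ is closed under multiplication. So $G$ is a smooth connected unipotent group, and it preserves $Z'^p-\bar f$.

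\begin{Lemma}\label{lem:split}
The group $G$ is nontrivial and split.
\end{Lemma}

\begin{proof}
If $G=1$, then $\|c\otimes1-1\otimes c\|<r_y$. By \eqref{eq:descent} there is $c'\in B$ with $|c-c'|<r_y$, and then $|y-c'|\leq r_y$ in $K^\U$. Every monic polynomial $h$ over $F^\U$ satisfies $|h(y)|\geq r_y^{\deg h}$. So the residue of $(y-c')/\pi_y$ is transcendental over $\kappa$, contradicting \eqref{eq:rank}.

Suppose $G$ is not split. By (Q4) there is a nontrivial homomorphism $(\chi_i)\colon G\to\Ga^n$ whose image is killed by some $\Pi$ as in Lemma \ref{lem:additive}. Lift $\chi_i(g)\in S$ to $x^{(i)}\in R\otimes_BR$. Then $\|x^{(i)}_{13}-x^{(i)}_{12}-x^{(i)}_{23}\|<1$. Applying a functional $\lambda$ to the first factor gives $c_i\in R$ with
\[
\|x^{(i)}-(1\otimes c_i-c_i\otimes1)\|<1.
\]
Put $\mathbf c=(c_i)$. Then $\|1\otimes\Pi(\mathbf c)-\Pi(\mathbf c)\otimes1\|<1$, so $\Pi(\mathbf c)\in B+R^\circ$ by \eqref{eq:descent}. Lemma \ref{lem:additive} gives $c_i\in B+R^\circ$. Since $R/B$ is immediate, $\|1\otimes c_i-c_i\otimes1\|<1$. Hence all $\chi_i(g)$ vanish, which is a contradiction.
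\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
By Lemma \ref{lem:split} and (Q4) there is a central embedding $\iota\colon\Ga\to G$. Let $\kappa'$ be the residue field of $R'$, and consider $\iota'=g'\iota g'^{-1}$ over $S'$. Its two pullbacks to $S'\otimes_{\kappa'}S'\subset\red(R'\otimes_BR\otimes_BR)$ agree, because $g'_{13}=g'_{12}g_{23}$ and $g_{23}$ commutes with $\iota$. So $\iota'$ is defined over $\kappa'$. It is an action of $\Ga$ preserving $Z'^p-\bar f'$. It is nontrivial on $(s,X)$, since otherwise it would fix $Z'^p$ and hence $Z'$. Thus $\Ga$ acts nontrivially on $\kappa'[s,X]$ and preserves $\bar f'$ modulo $p$-th powers.

By (Q5) we can write $\kappa'[s,X]=\kappa'[\xi,\ell]$, where $v\in\Ga$ fixes $\xi$ and sends $\ell$ to $\ell+h(v,\xi)$ with $\deg_vh>0$. Modify $\bar f'$ by a $p$-th power so that its degree $n$ in $\ell$ is minimal. Let $e(\xi)$ be its leading coefficient, and suppose $n>0$. If $p\mid n$, the leading coefficient in $v$ of $\bar f'(\xi,\ell+h)-\bar f'(\xi,\ell)$ is $e(\xi)$ times an $n$-th power. It must be a $p$-th power, so $e(\xi)$ is one, contrary to minimality. If $p\nmid n$, then $\partial\bar f'/\partial\ell$ is invariant, so $n=1$. Hence $\bar f'\equiv e_0(\xi)+e_1(\xi)\ell$ modulo $p$-th powers.

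By (Q5) again, $\xi$ and $\ell$ lift to coordinates of $R'^\circ[s,X]$, which are also coordinates of $R'[Y,W]$. Evaluation at $(y,w)$ maps $R'^\circ[s,X]$ into $(K^\U)^\circ$. So in $K^\U$ the element $f$ differs by less than $\delta$ from the sum of a $p$-th power and a polynomial over $R'[\xi]$ of degree at most $1$ in $\ell$.

The change of coordinates is a product of affine and triangular maps over $R'=F^\U$. It is therefore represented by coordinates $\xi_n,\ell_n$ of $F[Y,W]$ of bounded degree. For $\U$-almost all $n$ we have $K=F\{\xi_n\}\{\ell_n\}$, and $f$ is equivalent to a polynomial of degree at most $1$ in $\ell_n$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first combine the previous sections.

\begin{Theorem}\label{thm:simple}
Every analytic field of type $(a,m)$ with $m\geq1$ and $a+m\leq3$ is simple.
\end{Theorem}

\begin{proof}
We use induction on $m$. A field of type $(a,m-1)$ is trivially simple of type $(a,m)$. So let $L$ be finite over $E\{y\}$, where $E$ has type $(a,m-1)$ and $y\notin E^a$. Let $L_s$ be the maximal separable subextension of $L/E\{y\}$. By Krasner's lemma and (Q2), $L_sE_1=E_2\{z\}$. For a large power $q$ of $p$, the simple field $E_2^q\{z^q\}$ lies in $L_s$, and $L$ is finite and purely inseparable over it. We may therefore assume that $L=K(f^{1/p})$ with $K$ simple.

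Suppose $L$ is not simple. Then $K$ is not of type $(a,m-1)$, and by Proposition \ref{prop:infinite} all its presentations have finite depth. By Lemmas \ref{lem:finite} and \ref{lem:compare}, a presentation in which $f$ has degree $n$ yields a split one in which the degree is at most $\max(n,1)$. Choose a split presentation $K=E\{w\}$ in which the degree $N$ of $f$ is least. By Lemmas \ref{lem:normal} and \ref{lem:tame}, $N>0$ and $p\mid N$.

If $m\geq2$, then $E$ is simple by induction. If all presentations of $E$ had infinite depth, Proposition \ref{prop:exchange} would contradict the minimality of $N$. So one of them has finite depth. By Lemma \ref{lem:finite}, either $E=F$ or $E=F\{y\}$ with $y$ split, where $F$ has type $(a,m-2)$. If $m=2$, then $F$ is Abhyankar. If $m=3$, then $a=0$, and by induction $F=k$ or $F=k\{u\}$ with $u$ split. If $m=1$, then $F:=E$ is Abhyankar. In all cases Proposition \ref{prop:tower} and Lemma \ref{lem:tame} show that $L$ is simple, a contradiction.
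\end{proof}

To pass from fields to rings we use an approximation property. In the rest of the section, ``semistable'' means strictly semistable of index $r$.

\begin{Lemma}\label{lem:approx}
Let $L$ have type $(a,m)$ with $a+m\leq3$, and let $r$ be the rational rank of $|L^\times|/|k^\times|$. Let $0\neq\varpi\in k^\circ$, and let $\mathcal A$ be a finitely presented $k^\circ$-algebra. Then every homomorphism $\mathcal A\to L^\circ/\varpi$ factors through $\mathcal S/\varpi$, for some semistable $\mathcal S$ and some homomorphism $\mathcal S\to L^\circ$.
\end{Lemma}

\begin{proof}
Let $m=0$, and take $x_1,\dots,x_a$ as in (Q1). Scale $x_1,\dots,x_r$ by elements of $k$ so that their absolute values are slightly less than $1$. Choose $\pi\in k$ so that $x_0=\pi/(x_1\cdots x_r)$ has the same property. The simplex attached to $k^\circ[x_0,\dots,x_r]$ is then as small as we like. So this ring contains any given finite set of monomials $cx_1^{i_1}\cdots x_r^{i_r}$ of absolute value at most $1$, with $c\in k$ and $i_j\in\mathbf Z$.

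A nonzero polynomial in $x_1,\dots,x_a$ is such a Laurent monomial times the sum of a unit of $k(x)^\circ$ lying in $k^\circ[x_{r+1},\dots,x_a]$ and terms of absolute value $<1$. Hence every finite subset of $k(x)^\circ$ lies in the local ring of some $k^\circ[x_0,\dots,x_a]$ at the center of the valuation. Since $L^\circ$ is the completion of an ind-\'etale $k(x)^\circ$-algebra, the claim follows.

Let $m\geq1$. By Theorem \ref{thm:simple}, $L=E\{y\}$, and by induction we may assume $y\notin E^a$. Lift the images of the generators of $\mathcal A$ to $E[y]$. Choose a tube on which these lifts, and the results of substituting them into the relations of $\mathcal A$, are identically zero or have no zeros. Their supremum norms then equal their absolute values at $y$. So the homomorphism factors through $E'^\circ\la T\ra/\varpi=E'^\circ[T]/\varpi$. By finite presentation and the induction hypothesis for $E'$, it factors through $\mathcal S[T]/\varpi$ for some semistable $\mathcal S\to E'^\circ$.
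\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $a=\rk(K/k)$. Then $\widehat K$ has type $(a,d-a)$.

(i) Applying Theorem \ref{thm:simple} repeatedly, we get $\widehat K=B\{y_1,\dots,y_{d-a}\}$ with $B$ Abhyankar. By (Q1), $B$ is finite and unramified over some $k\{x_1,\dots,x_a\}$. Take the $x_i$ and the $y_j$ as $t_1,\dots,t_d$.

(ii) We use a smoothing argument of the kind introduced by Elkik \cite{Elk73}; compare \cite{Pop21}. By \cite[Tag 07C3]{stacks}, it suffices to factor the inclusion of each finitely generated subalgebra $k^\circ[X_1,\dots,X_n]/I\subset K^\circ$ through a semistable algebra. Let $x\in(K^\circ)^n$ be the image of $X$. By generic smoothness over $k$, there are $F=(F_1,\dots,F_c)$ in $I$ and $h\in k^\circ[X]$ with $hI\subset(F)k[X]$, and a partition $X=(X',X'')$, such that
\[
\Delta(x)h(x)\neq0,\qquad\text{where }\Delta=\det(\partial F/\partial X').
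\]
Choose $0\neq\varpi\in k^\circ$ with $|\varpi|<|\Delta(x)h(x)|$. Apply Lemma \ref{lem:approx}, modulo $\varpi^3$, to $\widehat K$ and the algebra $k^\circ[X,V]/(F,\,V\Delta h-\varpi)$. We obtain a semistable $\mathcal S\to\widehat K^\circ$.

We next replace $\widehat K^\circ$ by $K^\circ$. After localizing, $\mathcal S=\mathcal S_0[Y]/(H)$ is standard smooth over $\mathcal S_0=k^\circ[x_0,\dots,x_r]/(x_0\cdots x_r-\pi)$. Approximate the images of $x_1,\dots,x_r$ and of $Y$ closely by elements of $K$, and let $x_0$ be determined by the relation. Let $\mathcal S_1$ be $\mathcal S_0[Y,U]/(H-\varpi^3U)$ with the Jacobian minor inverted. It is semistable and maps to $K^\circ$, and there is a map $\mathcal S\to\mathcal S_1/\varpi^3$ compatible with the maps to $K^\circ/\varpi^3$. After a further localization we therefore have $\xi\in\mathcal S_1^n$ such that
\[
\xi\mapsto x\bmod\varpi^3,\qquad F(\xi)\in\varpi^3\mathcal S_1^c,\qquad\varpi\in\Delta(\xi)h(\xi)\mathcal S_1 .
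\]

The matrix $M=\varpi\cdot(\partial F/\partial X')(\xi)^{-1}$ has entries in $\mathcal S_1$. Substitute $X'=\xi'+\varpi^2Z'$ and $X''=\xi''+\varpi^3Z''$. Then $MF(X)=\varpi^3G(Z)$, where $\partial G/\partial Z'$ is the identity modulo $\varpi$. Also $h(X)=h(\xi)h_1(Z)$ with $h_1\equiv1\bmod\varpi$. Let $\mathcal S_2$ be $\mathcal S_1[Z]/(G)$ with $h_1$ and $\det(\partial G/\partial Z')$ inverted. It is smooth over $\mathcal S_1$, hence semistable and $\varpi$-torsion free. In $\mathcal S_2$ we have $F(X)=0$, and $h(X)$ divides $\varpi$. So $I$ maps to zero. Solving $X=x$ for $Z$ defines a map $\mathcal S_2\to K^\circ$, which gives the required factorization.

(iii) If $\widehat K/K$ is separable, then $[\widehat K:\widehat K^p]\geq[K:K^p]=p^d$. The elements $t_i$ of (i) generate $\widehat K$ over $\widehat K^p$, so they form a $p$-basis. By Lemma \ref{lem:lift}, an automorphism of $\widehat K$ over $k$ moves them into $K$, and we may assume $t_i\in K$. They are $p$-independent in $K$, so $K/k(t)$ is finite and separable. In rank one, a finite separable extension of Henselian fields has the same degree, value groups and residue fields as its completion. Hence $K^h/k(t)^h$ is unramified. If $K/k$ is immediate, this extension is trivial.
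\end{proof}

\begin{Remark}
Propositions \ref{prop:infinite} and \ref{prop:exchange} hold in every dimension. The bound $d\leq3$ enters in Proposition \ref{prop:tower}, which handles at most two split variables over a base that is Abhyankar or of the form $k\{u\}$. For $d=4$ one meets two split variables over a variable of infinite depth, as well as towers of four split variables. Our arguments do not treat these cases.
\end{Remark}

\end{document}
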